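\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FR}{\operatorname{ind_{FR}}}
\newcommand{\EH}{\operatorname{ind_{EH}}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\eps}{\varepsilon}

\title{Ekeland--Hofer and equivariant symplectic homology capacities:\\
equality for $k\ge2$ on all compact sets, and the gap at $k=1$}
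\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $k\ge2$ the $k$-th Ekeland--Hofer capacity equals the $k$-th capacity from rational $S^1$-equivariant symplectic homology. This holds for all Liouville domains in $\R^{2n}$ and, with the ambient definition of symplectic homology, for all compact sets. For $k=1$ we prove the inequality $c_1^{EH}\le c_1^{GH}$. It is strict for some star-shaped domains in every dimension $2n\ge6$, and the supremum of $c_1^{GH}/c_1^{EH}$ over star-shaped domains is at least $\lfloor n/2\rfloor$. This extends a statement of Gutt and Ramos for $k\ge2$ and corrects it for $k=1$.
\end{abstract}

\section{Introduction}

Following Gromov's non-squeezing theorem \cite{Gr}, Ekeland and Hofer \cite{EH1} proposed to measure subsets of $(\R^{2n},\omega)$ by \textbf{symplectic capacities}: numbers that are monotone under symplectic maps and scale like area. We compare two sequences of capacities. The Ekeland--Hofer capacities $c_k^{EH}$ \cite{EH2} are minimax values of the action functional, and they are defined for every bounded subset of $\R^{2n}$. The Gutt--Hutchings capacities $c_k^{GH}$ \cite{GH} come from positive $S^1$-equivariant symplectic homology over $\Q$, and they are intrinsic invariants of Liouville domains.

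That the two sequences agree on star-shaped domains was conjectured in \cite[Conjecture 1.9]{GH}, and it is stated for all $k$ by Gutt and Ramos \cite[Theorem 1.2]{GR}. However, one definition is homotopical and the other is homological, and both make sense far beyond star-shaped domains.

\begin{question}\label{q}
For which $k$, and for which $X\subset\R^{2n}$, is $c_k^{EH}(X)=c_k^{GH}(X)$?
\end{question}

\subsection{The main results}

By a \textbf{Liouville domain in $\R^{2n}$} we mean a compact domain $X$ with smooth boundary and a Liouville form $\lambda$ that differs from the standard form $\lambda_0$ by an exact form. These are the domains of restricted contact type. In Section \ref{sec:GH} we extend $c_k^{GH}$ from these domains to all compact sets.

\begin{theorem}\label{thm:A}
For every compact set $X\subset\R^{2n}$, and in particular for every Liouville domain in $\R^{2n}$,
\[
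c_k^{EH}(X)=c_k^{GH}(X)\quad\text{for all }k\ge2,\qquad\text{and}\qquad c_1^{EH}(X)\le c_1^{GH}(X).
\]
\end{theorem}

Thus, for $k\ge2$, the Ekeland--Hofer capacities of Liouville domains in $\R^{2n}$ inherit the monotonicity proved in \cite{GH}. They are monotone under exact symplectic embeddings, whether or not these extend to $\R^{2n}$. The restriction $k\ge2$ cannot be removed, even if one allows a constant factor independent of the dimension.

\begin{theorem}\label{thm:B}
\begin{enumerate}
\item[(a)] For all small $\eps>0$, the smooth star-shaped domain
\[
X=\Big\{(z',z'',y)\in\C^3\ \Big|\ \pi(|z'|^2+|z''|^2)+\eps\,\frac{|y^2-z'\overline{z''}|^2}{|z'|^2+|z''|^2+|y|^2}\le1\Big\}
\]
satisfies $c_1^{EH}(X)<c_1^{GH}(X)$.
\item[(b)] For every $n\ge4$ and every $L<\lfloor n/2\rfloor$, there is a smooth star-shaped domain $X\subset\R^{2n}$ with $c_1^{EH}(X)\le1$ and $c_1^{GH}(X)\ge L$.
\end{enumerate}
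\end{theorem}

On convex domains the two first capacities are known to agree, both being the least action of a closed characteristic \cite{Si,AK,Ir}. For star-shaped domains, our results leave one case of Question \ref{q} undecided, namely $k=1$ in $\R^4$. We also do not know whether $c_1^{GH}/c_1^{EH}$ is bounded in a fixed dimension.

The distinction between $k=1$ and $k\ge2$ has been announced before. Li and Zhang \cite[Theorem 1.26]{LZ} announce, with proofs deferred to a later article, that on smooth star-shaped domains $c_k^{EH}$ equals their sheaf-theoretic capacity $\widehat c_k$ for $k\ge2$, and that this can fail for $k=1$. The equality $\widehat c_k=c_k^{GH}$ depends on their Conjecture 1.23. They also report that Gutt and Ramos have found a dynamically convex domain with $c_1^{EH}<c_1^{GH}$; no dimension or construction is given.\footnote{The inequality for $k=1$ is printed in \cite{LZ} as $\widehat c_1\le c_1^{EH}$. Ours goes the other way, as does the reported example.} Theorem \ref{thm:A} assumes neither a conjecture nor star-shapedness, and Theorem \ref{thm:B} gives examples in all dimensions $2n\ge6$, with unbounded ratio. For convex domains, an upper bound for $c_k^{EH}$ by the invariants of Clarke's dual functional was proved in \cite{BBLM}, and Matijevi\'c \cite{Ma} identified those invariants with $c_k^{GH}$. The dependence of equivariant capacities on the coefficients is studied in \cite{CGG,De}.

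We use no result of \cite{GR}. The proof given there passes through the Fadell--Rabinowitz index of a set $\{\eps\le\Ac_H\le c\}$, see \cite[Lemma 1.9]{GR}. For $0<\eps<c$ this set contains a sphere in the span of all sufficiently high positive Fourier modes, so its index is infinite.

\subsection{The Ekeland--Hofer capacities}\label{sec:EH}

The group $G=S^1=\R/\Z$ acts by time shift on $E=H^{1/2}(S^1,\C^n)$. For $x=\sum_j e^{2\pi ijt}x_j$ put $\|x\|^2=|x_0|^2+2\pi\sum_j|j||x_j|^2$. Split $E=E^+\oplus E^0\oplus E^-$ according to the sign of $j$, and let $S^+$ be the unit sphere of $E^+$. Set
\[
A(x)=\tfrac12\big(\|x^+\|^2-\|x^-\|^2\big),\qquad \Ac_H(x)=A(x)-\int_0^1H(x(t))\,dt.
\]
Let $\FF$ be the set of smooth functions $H\ge0$ on $\C^n$ that vanish on some nonempty open set and for which $H-a|z|^2$ is constant outside a compact set. Here $a\in(0,\infty)\setminus\pi\Z$ is the \textbf{slope} of $H$. Let $\FF(X)$ consist of those $H\in\FF$ that vanish near $X$. In \cite{EH2} the constant is zero; by monotonicity in $H$ this does not affect the infimum \eqref{eq:EH}.

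Cohomology is Alexander--Spanier cohomology, with coefficients in $\Q$ unless we say otherwise. Let $u$ generate $H^2(BG)$. The Fadell--Rabinowitz index \cite{FR} of a $G$-space $T$ is
\[
\FR(T)=\inf\{j\ge0\mid u^j=0\text{ in }H_G^*(T)\}.
\]
It is monotone under equivariant maps, and a compact invariant subset of $E$ has an invariant neighborhood of the same index. The unit sphere of a complex representation without nonzero fixed vectors has index equal to the complex dimension of the representation.

The group $\Gamma$ of \cite{EH2} consists of the homeomorphisms of $E$ of the form
\[
h(x)=e^{\gamma^+(x)}x^++x^0+e^{\gamma^-(x)}x^-+K(x).
\]
The functions $\gamma^\pm$ are continuous, invariant, and bounded on bounded sets. The map $K$ is continuous and equivariant, and sends bounded sets to precompact sets. All three vanish on $\{A\le0\}$ and outside some ball. For invariant $\xi\subset E$ one sets $\EH(\xi)=\min_{h\in\Gamma}\FR(\xi\cap h(S^+))$, and then
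\begin{equation}\label{eq:EH}
c_k^{EH}(H)=\inf\Big\{\sup_\xi\Ac_H\ \Big|\ \EH(\xi)\ge k\Big\},\qquad c_k^{EH}(X)=\inf_{H\in\FF(X)}c_k^{EH}(H).
\end{equation}

\subsection{The equivariant symplectic homology capacities}\label{sec:GH}

A nondegenerate Liouville domain $X$ has a positive $S^1$-equivariant symplectic homology $CH(X)$. It comes with maps $\imath_L:CH^L(X)\to CH(X)$ from its filtered versions, an endomorphism $U$, and a map $\delta:CH(X)\to H_*(X,\partial X)\otimes H_*(BG)$. In \cite{GH}, the $k$-th capacity is the infimum of those $L$ for which some $\alpha\in CH^L(X)$ satisfies
\begin{equation}\label{eq:GHdef}
\delta U^{k-1}\imath_L\alpha=[X]\otimes[\mathrm{pt}].
\end{equation}
Degenerate domains are treated by approximation.

There is also an ambient description, in the spirit of \cite{FH2,V2,GS}. For $H\in\FF$ and a regular value $c>0$ of $\Ac_H$, let $HF_*^{>c}(H)$ be the $S^1$-equivariant Floer homology of $H$ over $\Q$ in the action window $(c,\infty)$. The regular values form an open dense set. Call $H_0\in\FF$ \textbf{radial} if it is a convex function of $|z|^2$ and $B=H_0^{-1}(0)$ is a ball. If its slope exceeds $\pi k$ and $c_0>0$ is small, the usual computation for the ball gives
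\begin{equation}\label{eq:ball}
HF^{>c_0}_{n-1+2k}(H_0)\cong CH_{n-1+2k}(B)\cong\Q.
\end{equation}
Given $H\in\FF$ of slope greater than $\pi k$, choose a radial $H_0\le H$ of the same slope. Let $c_k^{GH}(H)$ be the infimum of the regular values $c$ for which the continuation map
\begin{equation}\label{eq:cont}
HF^{>c_0}_{n-1+2k}(H_0)\longrightarrow HF^{>c}_{n-1+2k}(H)
\end{equation}
is zero for small $c_0$. By Proposition \ref{prop:floer} below, this does not depend on $H_0$. For compact $X$, let $c_k^{GH}(X)$ be the infimum of $c_k^{GH}(H)$ over all such $H\in\FF(X)$.

\begin{lemma}\label{lem:liouville}
For a Liouville domain in $\R^{2n}$, this number is the capacity defined in \cite{GH}.
\end{lemma}

\subsection{The idea of the proofs}

We compare both capacities with a finite-dimensional minimax. Reductions of this kind go back to \cite{CZ}, and were applied to capacities in \cite{V1}. Let $V=V_N\subset E$ be spanned by the modes $|j|\le N$, and write $V=V^+\oplus V^0\oplus V^-$. Put $d=nN=\dim_\C V^+$ and $f_N=\Ac_H|_V$. Define
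\[
\rho_k(H,N)=\sup\big\{c\ge0\mid\FR(\{f_N>c\})>d-k\big\},\qquad\rho_k(H)=\liminf_{N\to\infty}\rho_k(H,N).
\]
Theorem \ref{thm:A} follows from the next three statements by taking the infimum over $H$.

\begin{proposition}\label{prop:upper}
For $H\in\FF$ and $k\ge1$, we have $c_k^{EH}(H)\le\rho_k(H)$.
\end{proposition}

\begin{proposition}\label{prop:lower}
For $H\in\FF$ and $k\ge2$, we have $c_k^{EH}(H)\ge\rho_k(H)$.
\end{proposition}

\begin{proposition}\label{prop:floer}
For $k\ge1$ and $H\in\FF$ of slope greater than $\pi k$, we have $c_k^{GH}(H)=\rho_k(H)$.
\end{proposition}

The main point is Proposition \ref{prop:lower}. The obstructions to pushing $S^+$ off a sublevel set have coefficients in stable homotopy groups of spheres, and rational homology sees them only modulo torsion. Let $\C_M$ denote the representation of weight $M$. When $k\ge2$ we may leave an intersection that maps to $\C_M^{k-1}\setminus\{0\}$, and $M$ is at our disposal. Passing to a multiple of $M$ kills the torsion. When $k=1$ there is no such freedom, and Theorem \ref{thm:B} comes from a class that survives over $\Q$ but vanishes modulo $2$.

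\subsection{Organization of the paper}

Section \ref{sec:index} contains the proofs of Propositions \ref{prop:upper} and \ref{prop:lower}, which use no Floer theory. In Section \ref{sec:floer} we prove Proposition \ref{prop:floer} and Lemma \ref{lem:liouville}. Section \ref{sec:first} proves Theorem \ref{thm:B}.

\section{The Ekeland--Hofer index of a sublevel set}\label{sec:index}

\subsection{Preliminaries}

Fix $H\in\FF$ of slope $a$. Put $\bar H=H-a|z|^2$ and $C_0=\sup|\nabla\bar H|$. Let $W=W^+\oplus W^-$ be the orthogonal complement of $V$ in $E$. For $w\in W$ we have $\|w\|_{L^2}^2\le\|w\|^2/2\pi N$. So if $\pi N\ge4a$, which we assume in this section, then
\begin{equation}\label{eq:sandwich}
\big|\Ac_H(v+w)-f_N(v)-A(w)\big|\le\tfrac14\|w\|^2+\eps_N\qquad(v\in V,\ w\in W),
\end{equation}
where $\eps_N=C_0^2/\pi N$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] The number $\rho_k(H)$ is positive, nonincreasing in $H$, and $1$-Lipschitz for the uniform distance.
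\item[(b)] If $c$ is a regular value of $\Ac_H$, then some interval around $c$ contains no critical value of $\Ac_H$, and none of $f_N$ for all large $N$. If $c>0$, then $\rho_k(H)\ne c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $H$ vanishes near $z_0$, then $H\le C|z-z_0|^4$. Since $E\subset L^4$, the functional $\Ac_H$ has a positive lower bound on $z_0+rS^+$ for small $r$. This sphere meets $V$ in a set of index $d$. The other assertions follow from inclusions of superlevel sets.

(b) The quadratic form $A-a\|\cdot\|_{L^2}^2$ is nondegenerate and $\nabla\bar H$ is bounded. Hence each $f_N$ satisfies the Palais--Smale condition, and the critical points of $\Ac_H$ and of all the $f_N$ are uniformly bounded in $H^1$. A sequence of critical points of $\Ac_H$, or of $f_N$ with $N\to\infty$, therefore subconverges in $E$ to a critical point of $\Ac_H$. This gives the interval. For $c'$ in it, the equivariant homotopy type of $\{f_N>c'\}$ is constant, so $\rho_k(H,N)$ is not an interior point of it.
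\end{proof}

Let $P=\{v\in V\mid A(v)>0\}$, $S=S^+\cap V$ and $D=V^-\oplus V^0\oplus\R$. Define
\[
\nu:P\to D,\qquad\nu(v)=\Big(\frac{v^-}{\sqrt{2A(v)}},\ v^0,\ \log\|v^+\|\Big).
\]
Then $v\mapsto(v^+/\|v^+\|,\nu(v))$ is an equivariant diffeomorphism $P\cong S\times D$, and $\nu^{-1}(0)=S$. The stabilizers in $P$ are cyclic groups $C_r$ with $r\le N$. Rational equivariant cohomology of subsets of $P$ is therefore the cohomology of their quotients. For $c>0$ put
\[
Y=\{f_N>c\},\qquad Z=P\setminus Y.
\]
Note that $Y\subset P$, because $H\ge0$.

Suppose that $g$ is an equivariant map with compact zero set, from a locally compact $G$-space $T$ with finite stabilizers to an oriented representation. Pulling back the Thom class gives a class $e(g)\in H_c^*(T/G)$. It is invariant under homotopies whose total zero set is compact.

\begin{lemma}\label{lem:dual}
Let $m\ge0$. The class $u^me(\nu)$ vanishes in $H_c^*(Z/G)$ if and only if $\FR(Y)\ge d-m$. The same holds for the fixed sets of $C_r$, with $d$ replaced by $d_r=n\lfloor N/r\rfloor$.
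\end{lemma}

\begin{proof}
By the Thom isomorphism, $H_c^*(P/G)$ has basis $u^je(\nu)$, $0\le j<d$. So both conditions hold if $m\ge d$. Let $m<d$. The class vanishes on $Z$ exactly when the map
\[
H_c^{\dim D+2m}(Y/G)\longrightarrow H_c^{\dim D+2m}(P/G)\cong\Q
\]
is nonzero. The spaces $Y/G\subset P/G$ are oriented orbifolds of dimension $\dim D+2d-2$. By Poincar\'e duality, the transpose of this map is the restriction from $P/G$ to $Y/G$ in degree $2(d-1-m)$. That is nonzero exactly when $u^{d-1-m}\ne0$ on $Y$. The proof for fixed sets is identical.
\end{proof}

\subsection{Proposition \ref{prop:upper}}

The argument is a Galerkin approximation, as in \cite[Proposition 1]{EH2}.

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $c>\rho_k(H,N)$. By Lemma \ref{lem:dual}, $u^{k-1}e(\nu)\ne0$ on $Z$. Put
\[
\xi=\{v+w\mid v\in V,\ f_N(v)\le c,\ w\in W^-\}.
\]
By \eqref{eq:sandwich}, $\Ac_H\le c+\eps_N$ on $\xi$. So it is enough to show that $\EH(\xi)\ge k$.

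Let $h\in\Gamma$, and let $\gamma^\pm$ and $K$ be the data of $h^{-1}\in\Gamma$. Then $h(S^+)$ is the zero set of the map
\[
\Pi(x)=\Big(x^-+e^{-\gamma^-(x)}K(x)^-,\ x^0+K(x)^0,\ \|h^{-1}(x)^+\|-1\Big)\in E^-\oplus E^0\oplus\R.
\]
Let $\Pi_0(x)=(x^-,x^0,\|x^+\|-1)$. The difference $\Pi-\Pi_0$ has precompact image, and it vanishes on $\{A\le0\}$ and outside a ball. For $N'>N$, let $\Pi_{N'}$ be the restriction of $\Pi$ to $\xi\cap V_{N'}$, followed by the orthogonal projection to $V_{N'}^-\oplus V^0\oplus\R$.

If $v+w$ is a zero of $\Pi|_\xi$ or of some $\Pi_{N'}$, then $v$ lies in a fixed bounded subset of $V$ and $w$ lies in a fixed compact subset of $W^-$. Hence $T=\xi\cap h(S^+)$ is compact, and every neighborhood of $T$ contains the zero set $T'$ of $\Pi_{N'}$ once $N'$ is large.

Suppose that $\FR(T)<k$. Choose an invariant neighborhood $O$ of $T$ on which $u^{k-1}=0$, and choose $N'$ with $T'\subset O$. The space
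\[
Z'=\xi\cap V_{N'}\cap\{A>0\}=\{v+w\mid v\in Z,\ w\in W^-\cap V_{N'},\ \|w\|^2<2A(v)\}
\]
is an open disc bundle over $Z$. The linear homotopy from $\Pi_{N'}$ to $\Pi_0$ has compact zero set in $Z'$. So $e(\Pi_{N'})=e(\Pi_0)$, and this is the image of $\pm e(\nu)$ under the Thom isomorphism. In particular $u^{k-1}e(\Pi_{N'})\ne0$. On the other hand, $e(\Pi_{N'})$ comes from $H_G^*(Z'\cap O,(Z'\cap O)\setminus T')$, and $u^{k-1}$ annihilates this module. This is a contradiction.
\end{proof}

For $k=1$ the same argument works with other coefficients.

\begin{lemma}\label{lem:mod2}
If the restriction $H^{2d-1}(P;\Ftwo)\to H^{2d-1}(Y;\Ftwo)$ is zero, then $c_1^{EH}(H)\le c+\eps_N$.
\end{lemma}

\begin{proof}
Use non-equivariant classes with coefficients in $\Ftwo$. Duality on $P$, as in Lemma \ref{lem:dual}, shows that $e(\nu)\ne0$ in $H_c^*(Z;\Ftwo)$. If $\xi\cap h(S^+)$ were empty, then $\Pi_{N'}$ would have no zeros for large $N'$. The Thom isomorphism would then give $e(\nu)=0$. Hence $\EH(\xi)\ge1$.
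\end{proof}

\subsection{Killing the torsion}

\begin{lemma}\label{lem:obstruction}
Let $m\ge1$, and let $c>0$ be a regular value of $f_N$. Suppose that $\FR(Y^{C_r})\ge d_r-m$ for all $r\ge1$. Then for some $M\ge1$ there is a nowhere vanishing continuous equivariant map
\[
g=(g_1,g_2):Z\longrightarrow D\oplus\C_M^m
\]
that equals $(\nu,0)$ outside a compact subset of $Z$.
\end{lemma}

\begin{proof}
The space $Z$ is a smooth $G$-manifold with boundary. It therefore has a locally finite equivariant triangulation \cite{Il}, with cells $G/C_r\times\mathbb D^j$. Take $M$ divisible by $N!$, so that all stabilizers act trivially on $\C_M$.

On $Z^{C_r}$, the class of the map $(\nu,0)$ to $D^{C_r}\oplus\C_M^m$ is $\pm(Mu)^me(\nu)$. It vanishes by Lemma \ref{lem:dual}. Cohomology with compact supports is the direct limit of cohomology relative to subcomplexes containing all but finitely many cells. So we can choose such a subcomplex $Z_0$, disjoint from $S$, for which
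\begin{equation}\label{eq:vanish}
\text{the Thom class pulls back under $(\nu,0)$ to zero in }H^*(Z^{C_r}/G,Z_0^{C_r}/G;\Q)
\end{equation}
for every $r\le N$. This condition does not depend on $M$.

Put $g=(\nu,0)$ on $Z_0$. We extend $g$ without zeros over the remaining cells with stabilizer $C_r$, for $r=N,N-1,\dots,1$ in turn. At any stage we may compose $g$ with the equivariant map
\[
\psi_l:D\oplus\C_M^m\to D\oplus\C_{lM}^m,\qquad\psi_l(y,\zeta_1,\dots,\zeta_m)=(y,\zeta_1^l,\dots,\zeta_m^l).
\]
This creates no zeros and does not change $g$ on $Z_0$.

Fix $r$, and write $N_r=\lfloor N/r\rfloor$. The map $g$ is already defined on the union $B_r$ of $Z_0^{C_r}$ and the cells whose stabilizer strictly contains $C_r$. We must extend it to $Z^{C_r}$, with values in
\[
(D^{C_r}\oplus\C_M^m)\setminus\{0\}\simeq S^q,\qquad q=2n(N_r+1)+2m.
\]
On this sphere $\psi_l$ has degree $l^m$. We need two dimension bounds.
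\begin{enumerate}
\item[(i)] Every cell $G/C_{r'}\times\mathbb D^j$ of $Z^{C_r}$ has $j<\dim V^{C_r}=2n(2N_r+1)\le2q-2$.
\item[(ii)] If $C_{r'}$ strictly contains $C_r$, then $j<2n(2N_{2r}+1)\le2n(N_r+1)<q$.
\end{enumerate}

The group $G/C_r$ is connected and acts freely on $Z^{C_r}\setminus B_r$. By equivariant obstruction theory \cite[\S II.3]{tD}, $g$ extends over the cells with $j\le q$, and the first obstruction is a class
\[
o\in H^{q+1}(Z^{C_r}/G,B_r/G;\Z).
\]
This class is the pullback of the equivariant Thom class under any equivariant extension of $g$ in which zeros are allowed. Such an extension is linearly homotopic to $(\nu,0)$ relative to $Z_0^{C_r}$. By \eqref{eq:vanish}, the image of $o$ in $H^{q+1}(Z^{C_r}/G,Z_0^{C_r}/G;\Q)$ is therefore zero. By (ii), $H^q(B_r/G,Z_0^{C_r}/G;\Q)=0$. The exact sequence of the triple now shows that $o$ is a torsion class. Composing with $\psi_l$ multiplies $o$ by $l^m$, and $m\ge1$, so a suitable $l$ kills it. We can then extend $g$, relative to $B_r$, over the cells with $j\le q+1$.

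For a cell with $j>q+1$, the obstruction to extending over it is an element of $\pi_{j-1}(S^q)$. By (i) this group is in the stable range. Hence it is finite, by Serre's theorem, and $\psi_l$ acts on it as multiplication by $l^m$. A further composition kills the obstruction. There are only finitely many cells to treat, so the process ends.
\end{proof}

\subsection{Constructing the homeomorphism}

Next we turn $g$ into an element of $\Gamma$. We use high Fourier modes to lift a homotopy to an isotopy, which is an equivariant form of Klee's graph trick.

\begin{lemma}\label{lem:realize}
If there is a map $g$ as in the conclusion of Lemma \ref{lem:obstruction}, then $\EH(\{\Ac_H\le c-\eps_N\})\le m$.
\end{lemma}

\begin{proof}
\emph{Step 1: a homotopy of $P$.} By equivariant extension and smoothing \cite{Br}, we may assume that $g$ is a smooth equivariant map on $P$, has no zeros on $Z$, and equals $(\nu,0)$ outside a compact invariant set $C\subset P$. In the coordinates $P\cong S\times D$, put
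\[
F_t(s,y)=\big(s,(1-t)y+t\,g_1(s,y)\big),\qquad0\le t\le1.
\]
Then $F_0=\mathrm{id}$, each $F_t$ is the identity outside $C$, and $F_1^{-1}(S)=g_1^{-1}(0)$. Choose a smooth invariant function $\chi:P\to[0,1]$ with compact support that equals $1$ near $C$.

\emph{Step 2: lifting to an isotopy.} Let $z_1,\dots,z_d$ be the complex Fourier coordinates of $V^+$, and let $y$ run through all the complex Fourier coordinates of $V$. Consider monomials
\[
z_i^{p_i},\qquad z_i^{p_i+1},\qquad z_i^{p_{i,y}}y.
\]
The $z_i$ have positive weights, so we can choose the exponents to make the weights of these monomials distinct and greater than $N$. Place each monomial in a complex line of the Fourier mode of its weight. This defines an equivariant map $\iota:V\to W_1$, where $W_1\subset W^+$ is a finite-dimensional subrepresentation.

At a point of $P$ some $z_i$ is nonzero. If $\chi(v)>0$, then ratios of components of $\chi(v)\iota(v)$ recover first $z_i$, then $\chi(v)$, and then every $y$. So $\chi\iota$ is an injective immersion on $\{\chi>0\}$.

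The set $Z_2=\{v\in Z\mid g_2(v)=0\}$ is closed in $P$, and $F_1(Z_2)\cap S=\emptyset$. Since $\chi$ has compact support, we can fix $\delta>0$ so small that
\begin{equation}\label{eq:miss}
F_1(v)+\delta\chi(v)\iota(v)\notin S^+\qquad\text{for all }v\in Z_2.
\end{equation}
Consider the path of maps $v\mapsto v+t\delta\chi(v)\iota(v)$, followed by the path $v\mapsto F_t(v)+\delta\chi(v)\iota(v)$. All of these are equivariant embeddings of $P$ in $P\times W_1$, equal to the inclusion outside $\operatorname{supp}\chi$. Extend the velocity field of this isotopy, cut it off, and average it over $G$. We obtain a compactly supported invariant vector field $\Xi_t$ on $P\times W_1$ that generates the isotopy.

Write points of $E$ as $x''+x'$, with $x''\in V\oplus W_1$ and $x'$ orthogonal to $V\oplus W_1$. Extend $\Xi_t$ to $E$ as $\beta(\|x'\|^2)\Xi_t(x'')$, where the cutoff $\beta$ equals $1$ near $0$. If $\beta$ has small enough support, the extended field is supported in a bounded set on which $A$ has a positive lower bound. It takes values in $V\oplus W_1$. So the final map $\phi$ of its flow belongs to $\Gamma$, and
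\[
\phi(v)=F_1(v)+\delta\chi(v)\iota(v)\qquad(v\in P).
\]

\emph{Step 3: the new sphere near $V$.} The set $\Sigma=\phi^{-1}(S^+)$ is closed and bounded, it lies in $V\oplus W^+$, and $A$ has a positive lower bound on it. We claim that for some $\eta>0$,
\begin{equation}\label{eq:near}
v+w\in\Sigma,\quad f_N(v)\le c,\quad\|w\|\le\eta\quad\Longrightarrow\quad v\in Z\text{ and }g_2(v)\ne0.
\end{equation}
Otherwise take counterexamples $v_i+w_i$ with $w_i\to0$ and $v_i\to v$. Then $v\in\Sigma$, so $v\in P$. Hence $v_i\in Z$ and $g_2(v_i)=0$ for large $i$. This gives $v\in Z_2$ and $\phi(v)\in S^+$, contrary to \eqref{eq:miss}.

\emph{Step 4: stretching.} For $\Lambda>1$ put $\Sigma_\Lambda=\{v+\Lambda w\mid v+w\in\Sigma\}$. Stretching $w$ does not decrease $A$. So we can choose a smooth cutoff $\theta$, depending only on $A(x)$ and $\|x\|^2$, which has bounded support in $\{A>0\}$ and equals $1$ on every $\Sigma_t$ with $1\le t\le\Lambda$. Consider the vector field $\theta(x)w^+$, where $w^+$ is the $W^+$-component of $x$. Its time $\log\Lambda$ map sends $\Sigma$ to $\Sigma_\Lambda$ and has the form
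\[
x\longmapsto e^{\gamma(x)}x^++x^0+x^-+(1-e^{\gamma(x)})v^+,
\]
where $v^+$ is the $V^+$-component of $x$. This map lies in $\Gamma$. Thus $\Sigma_\Lambda=h(S^+)$ for some $h\in\Gamma$.

Suppose that $x=v+\Lambda w\in\Sigma_\Lambda$ and $\Ac_H(x)\le c-\eps_N$. By \eqref{eq:sandwich},
\[
f_N(v)+\tfrac14\Lambda^2\|w\|^2\le c.
\]
Here $v$ stays in a bounded set independent of $\Lambda$. For large $\Lambda$ we get $f_N(v)\le c$ and $\|w\|\le\eta$. By \eqref{eq:near}, $x\mapsto g_2(v)$ is then an equivariant map from $\{\Ac_H\le c-\eps_N\}\cap h(S^+)$ to $\C_M^m\setminus\{0\}$. The target has index $m$.
\end{proof}

\subsection{Proposition \ref{prop:lower}}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $m=k-1\ge1$ and $0<c<\rho_k(H)$. Choose $N_0$ with $\rho_k(H,N')>c$ for all $N'\ge N_0$. Choose $r_0$ with
\[
\frac{r_0}2-\sup_{y\in S^+}\int_0^1H(y)\,dt>c.
\]
Let $N\ge r_0N_0$ be large. After decreasing $c$ slightly, we may assume that it is a regular value of $f_N$.

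The points of $V^{C_r}$ are the loops $x(t)=y(rt)$ with $y\in V_{N'}$ and $N'=\lfloor N/r\rfloor$. For these,
\[
f_N(x)=rA(y)-\int_0^1H(y)\,dt.
\]
The correspondence $y\mapsto x$ preserves rational indices, since it changes the action of $G$ only by a finite covering.

If $r\ge r_0$, then $Y^{C_r}$ contains the image of $S^+\cap V_{N'}$, so its index is at least $d_r$. If $r<r_0$, then $N'\ge N_0$. Moreover $f_{N'}(y)>c$ implies $A(y)>0$, and hence $f_N(x)\ge f_{N'}(y)>c$. Therefore
\[
\FR(Y^{C_r})\ge\FR(\{f_{N'}>c\})\ge d_r-m.
\]
Lemmas \ref{lem:obstruction} and \ref{lem:realize} now give $\EH(\{\Ac_H\le c-\eps_N\})\le k-1$. Hence $c_k^{EH}(H)\ge c-\eps_N$. Let $N\to\infty$ and then $c\to\rho_k(H)$.
\end{proof}

\section{Equivariant symplectic homology}\label{sec:floer}

\subsection{The isomorphism}

The next result plays the role of the Floer--Morse isomorphisms of \cite{AK,Ma,GR}. Those are built from hybrid trajectories. We use continuation maps with a nonlocal perturbation instead, a device that also appears in \cite{SW}.

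\begin{proposition}\label{prop:iso}
Let $H_0\le H_1$ in $\FF$ have the same slope. Let $0<c_0\le c_1$, where $c_i$ is a regular value of $\Ac_{H_i}$. Put
\[
Y^i=V\cap\{\Ac_{H_i}>c_i\},\qquad Y^i_\infty=V\cap\{\Ac_{H_i}>C\},
\]
with $C$ above all critical values of both restrictions to $V$ and above $c_1$. For each $k$ and all large $N$, there are isomorphisms
\[
HF^{>c_i}_{n-1+2k}(H_i)\cong H_G^{2(d-k)}(Y^i,Y^i_\infty)\qquad(i=0,1)
\]
under which the continuation map becomes the restriction map.
\end{proposition}

\begin{proof}
Write $\Ac_H(x)=\frac12\langle\LL x,x\rangle_{L^2}-b(x)$, where $b(x)=\int\bar H(x)\,dt$ and $\LL$ multiplies the $j$-th mode by $2(\pi j-a)$. The operator $\LL$ is invertible.

We use the family model of equivariant Floer homology \cite[\S2.2]{BO}, with the standard complex structure. Let $\phi_M$ be the lift to $S^{2M+1}$ of the standard Morse function on $\C P^M$. One replaces $b$ by a small perturbation that depends on $\eta\in S^{2M+1}$ and is invariant under the diagonal action of $G$. The differential and the continuation maps count, modulo $G$, bounded solutions of
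\begin{equation}\label{eq:floer}
\partial_sx+\LL x=\nabla_xb_s(x,\eta),\qquad\dot\eta=-\nabla\phi_M(\eta).
\end{equation}
In a fixed degree the homology is independent of $M$ for large $M$.

\emph{Step 1: a larger class of equations.} Let $\pr_N$ be the orthogonal projection to $V$. We allow
\[
b_s(x,\eta)=\int_0^1K_s(t,x(t),\eta)\,dt+\varphi_s(\pr_Nx,\eta),
\]
where $K_s$ and $\varphi_s$ are smooth with bounded derivatives. Near each end of $\R$ we require that $b_s$ be independent of $s$ and that only one of its two terms be present. We check the facts on which the construction of Floer homology rests.

\emph{Compactness.} The Green's function of $\partial_s+\LL$, as an operator from $L^2$ to $E$, has norm at most $C|s|^{-1/2}e^{-\delta|s|}$ for some $\delta>0$. This is integrable. So every bounded solution of \eqref{eq:floer} satisfies
\begin{equation}\label{eq:apriori}
\|x(s)\|\le C_1\qquad\text{for all }s,
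\end{equation}
where $C_1$ depends only on $a$ and on $\sup\|\nabla_xb_s\|_{L^2}$. The nonlocal term in \eqref{eq:floer} is a trigonometric polynomial in $t$, with bounded coefficients that are as regular in $s$ as $\pr_Nx$. Interior estimates for the Cauchy--Riemann operator and bootstrapping therefore give uniform $C^l$ bounds for all $l$.

\emph{Index and orientations.} The linearization in $x$ is $\partial_s+\LL-B(s)$, where $B(s)$ is a path of bounded symmetric operators on $L^2$. For nondegenerate asymptotics it is Fredholm, and the spectral flow gives its index \cite{RS}. For fixed asymptotics these operators form an affine space. So the coherent orientations of \cite{FH1} extend to them.

\emph{Transversality.} Invariance is no constraint, because $G$ acts freely on $S^{2M+1}$. At a local end one perturbs the Hamiltonian, as in \cite{FHS}. At a nonlocal end the problem is finite-dimensional, see Step 3. For an $s$-dependent equation we perturb $K_s$ on a compact interval containing the region of $s$-dependence. A cokernel element orthogonal to all these perturbations vanishes on that interval. It then vanishes everywhere, by unique continuation at the two ends.

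The usual proofs of exponential convergence, breaking and gluing use only these facts and the smoothness of the nonlinear term, and the added term is smooth and of finite rank. So complexes, continuation maps and chain homotopies are defined for this class as usual.

\emph{Step 2: replacing $b$ by $b\circ\pr_N$.} Let $b_i$ correspond to $H_i$. The critical values of $\frac12\langle\LL x,x\rangle-b_i(\pr_Nx)$ are those of $\Ac_{H_i}|_V$. By Lemma \ref{lem:basic}(b), there is $\gamma>0$ such that neither these nor the critical values of $\Ac_{H_i}$ lie within $\gamma$ of $c_i$, for large $N$.

The bound \eqref{eq:apriori} holds for all convex combinations of $b_0$, $b_1$, $b_0\circ\pr_N$ and $b_1\circ\pr_N$, and for their small perturbations, with $C_1$ independent of $N$ and $M$. On the ball $\|x\|\le C_1$ we have
\[
|b_i(x)-b_i(\pr_Nx)|=O(N^{-1/2}).
\]
So the linear homotopies between $b_i$ and $b_i\circ\pr_N$ raise the action by at most $O(N^{-1/2})$, plus an arbitrarily small error from the perturbations. The same is true of the chain homotopies between their composites and the identity. For large $N$ the total is less than $\gamma$. These maps therefore preserve the subcomplexes of action below $c_i$, and induce mutually inverse isomorphisms in the window $(c_i,\infty)$.

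Passing from $b_0$ to $b_1\ge b_0$ does not raise the action, and the same holds after composing with $\pr_N$. Interpolating between the two ways around the resulting square shows that these isomorphisms commute with the continuation maps.

\emph{Step 3: the finite-dimensional complex.} Suppose that $b_s$ depends only on $\pr_Nx$ and $\eta$. The $W$-component of a bounded solution then solves $\partial_sw+\LL w=0$, so it vanishes. The linearization is the direct sum of a finite-dimensional Morse operator and an invertible operator. Thus, after a generic perturbation of $\varphi$, the complex is a Morse complex of the function induced by $\Ac_{H_i}|_V$ on
\[
\widetilde V=V\times_GS^{2M+1},
\]
and the continuation map is the Morse continuation map. The Morse index is the Floer degree plus $2d+n$. Indeed, the minimum of a small Hamiltonian has Floer degree $n$ and Morse index $\dim(V^-\oplus V^0)=2d+2n$.

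Reversing the flow turns this complex into the Morse cochain complex of the negative of the function. We have $\dim\widetilde V=4d+2n+2M$. So the Morse homology theorem \cite{Sa} identifies the homology in Floer degree $n-1+2k$ and window $(c_i,\infty)$ with
\[
H^{2(d-k)+2M+1}\big(Y^i\times_GS^{2M+1},\ Y_\infty^i\times_GS^{2M+1}\big),
\]
and it identifies the continuation map with restriction. Take $2M>\dim V$. The Gysin sequence of the $S^{2M+1}$-bundle over the Borel construction identifies this group naturally with $H_G^{2(d-k)}(Y^i,Y^i_\infty)$, because $H_G^*(Y^i,Y^i_\infty)$ vanishes in degrees above $\dim V$.
\end{proof}

\subsection{Proposition \ref{prop:floer}}

\begin{proof}[Proof of Proposition \ref{prop:floer}]
Apply Proposition \ref{prop:iso} to a radial $H_0$ and to $H_1=H$, with $c_0$ small and $c_1=c$.

The functional $\Ac_{H_i}$ differs by a bounded amount from the quadratic form $\frac12\langle\LL x,x\rangle$. High superlevel sets of the two are therefore interleaved, and neither has high critical values. So $Y^i_\infty$ is equivariantly homotopy equivalent to the unit sphere in the positive subspace of this form on $V$. That subspace has complex dimension $n(N-\lfloor a/\pi\rfloor)\le d-k$. Hence $H_G^*(Y_\infty^i)$ vanishes in odd degrees, and $u^{d-k}=0$ on $Y^i_\infty$.

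It follows that $u^{d-k}$ has a unique lift $\upsilon_i\in H_G^{2(d-k)}(Y^i,Y^i_\infty)$. This lift is nonzero exactly when $\FR(Y^i)>d-k$, and restriction sends $\upsilon_0$ to $\upsilon_1$. By Lemma \ref{lem:basic}(a), $\upsilon_0\ne0$ for small $c_0$. By \eqref{eq:ball}, $\upsilon_0$ is then a generator.

So if \eqref{eq:cont} is zero, then $\FR(\{f_N>c\})\le d-k$ for all large $N$, and $\rho_k(H)\le c$. If it is not zero, then $\FR(\{f_N>c\})>d-k$ for all large $N$, and $\rho_k(H)\ge c$. Since regular values are dense, $c_k^{GH}(H)=\rho_k(H)$.
\end{proof}

\subsection{Lemma \ref{lem:liouville}}

Let $X$ be a nondegenerate Liouville domain in $\R^{2n}$, contained in the interior of a ball $B$. We use the following known facts.
\begin{enumerate}
\item[(1)] For $c>0$ outside the action spectrum of $\partial X$, there is an exact sequence
\[
CH^c(X)\xrightarrow{\ \imath_c\ }CH(X)\longrightarrow SH^{S^1,(c,\infty)}(X)\cong\varinjlim HF^{>c}(H).
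\]
The limit runs over Hamiltonians on $\R^{2n}$ that are negative on $X$ and equal to $a|z|^2$ plus a constant at infinity. The transfer map $\Phi:CH(B)\to CH(X)$ is induced by continuation maps \cite{V2}, \cite[\S5.1 and \S8]{CO}.
\item[(2)] The maps $\delta$ intertwine $\Phi$ with the natural map $H_*(B,\partial B)\to H_*(X,\partial X)$, and they intertwine $U$ with the cap product by $u$, up to sign \cite{GH}.
\item[(3)] The transfer $SH(B)\to SH(X)$ is a unital ring map \cite{Ri}, so $SH(X)=0$. Hence $SH^{S^1}(X)=0$ by \cite{BO}, and $\delta$ is an isomorphism.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:liouville}]
Let $X$ be as above. All groups are $\Z$-graded by the trivialization of $T\R^{2n}$. So in \eqref{eq:GHdef} we may take $\alpha$ homogeneous, and then
\[
\delta\imath_L\alpha=\sum_{j\ge0}\beta_j\otimes[\C P^{k-1+j}],\qquad\beta_j\in H_{2n-2j}(X,\partial X).
\]
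Equation \eqref{eq:GHdef} says that $\beta_0=\pm[X]$ and that the other $\beta_j$ vanish. By (2) and (3), it is solvable exactly when the image of $\imath_L$ contains $\Phi(\sigma_k)$, where $\sigma_k$ generates $CH_{n-1+2k}(B)$.

By (1), for $L=c$ outside the spectrum this means that $\sigma_k$ maps to zero in $\varinjlim HF^{>c}(H)$. The functions $H-\eps$, with $H\in\FF(X)$ and $\eps>0$ small, are cofinal in this limit. Among pairs $H_0\le H$ with $H_0$ radial and $H_0^{-1}(0)=B$, those with equal slopes are cofinal. By \eqref{eq:ball}, the infimum of these $c$ is therefore $\inf_Hc_k^{GH}(H)$.

A degenerate Liouville domain lies between nondegenerate ones whose capacities in the sense of \cite{GH} are arbitrarily close to its own. The number defined in Section \ref{sec:GH} is monotone under inclusion, so the equality extends.
\end{proof}

This completes the proof of Theorem \ref{thm:A}.

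\section{The first capacity}\label{sec:first}

\subsection{Two criteria}

Let $F:\C^n\to[0,\infty)$ be homogeneous of degree two, and smooth and positive away from the origin. Put
\[
X=\{F\le1\},\qquad Q_L(x)=A(x)-L\int_0^1F(x)\,dt.
\]
Split $\C^n=\C^p\times\C^{n-p}$, and write loops as $x=(z,y)$. Let $z_1$ be the first Fourier coefficient of $z$, and let $y_0$ be the mean of $y$. Let $x_+$ be $x^+$ with the term $e^{2\pi it}z_1$ removed.

\begin{lemma}\label{lem:critup}
Let $O\subset(\C^p\setminus\{0\})\times\C^{n-p}$ be an open set whose projection to $\C^p\setminus\{0\}$ induces zero on $H^{2p-1}(\,\cdot\,;\Ftwo)$. Suppose that $Q_L(x)>0$ and $x_+=0$ together imply $(z_1,y_0)\in O$. Then $c_1^{EH}(X)\le L$.
\end{lemma}

\begin{proof}
Given $\delta>0$, choose $H\in\FF(X)$ with $H\ge LF-L-\delta$. Then $Y=\{f_N>L+\delta\}$ is contained in $\{Q_L>0\}$.

The generator of $H^{2d-1}(P;\Ftwo)$ is pulled back from $V^+\setminus\{0\}$ by $x\mapsto x^+$. Write $V^+=\C^p\times V_+$, with coordinates $(z_1,x_+)$. On $Y$, the map $x\mapsto x^+$ factors through
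\[
O'=(O\times V_+)\cup\big(\C^n\times(V_+\setminus\{0\})\big),
\]
by $x\mapsto((z_1,y_0),x_+)$. The map of pairs $(\C^n\times V_+,O')\to(V^+,V^+\setminus\{0\})$ is the product of $(\C^n,O)\to(\C^p,\C^p\setminus\{0\})$ with the identity of $(V_+,V_+\setminus\{0\})$. By the hypothesis and the K\"unneth formula, the generator pulls back to zero on $O'$, and hence on $Y$. Lemma \ref{lem:mod2} gives $c_1^{EH}(H)\le L+\delta+\eps_N$ for all large $N$.
\end{proof}

The lower bound uses a spectrality argument of the type found in \cite{EH1,Si}.

\begin{lemma}\label{lem:critlow}
Let $L>0$, and let $T\subset E$ be a bounded invariant set with $\inf_TQ_L>0$. Suppose that $\FR(T\cap V_N)\ge nN$ for all large $N$. Then $c_1^{GH}(X)\ge L$.
\end{lemma}

\begin{proof}
The action spectrum $\Spec$ of $\partial X$ is closed and nowhere dense. Decreasing $L$ slightly, we may assume $L\notin\Spec$. Let $H\in\FF(X)$. By Proposition \ref{prop:floer} it suffices to prove $\rho_1(H)\ge L$.

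Choose $0<\delta<1/2$ such that $H=0$ on $\{F\le1+3\delta\}$, and such that $(1+2\delta)\tau<L$ for all $\tau\in\Spec$ below $L$. Let $\theta$ be a smooth convex function with $\theta=0$ on $(-\infty,1+\delta]$ and $\theta'=1$ on $[1+2\delta,\infty)$. Choose $\beta>L$ outside $\Spec$ with $\beta\theta(F)\ge H$. Choose $a\notin\pi\Z$ with $a|z|^2>\beta F(z)$ for all nonzero $z\in\C^n$. Let $\chi$ be a smooth function that is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, with $\chi'>0$ in between. For $0\le s\le s_1$ and $R\ge s_1+2$, define
\[
h_s(t)=L\theta(t)+(\beta-L)\theta(t-s),\qquad K_s=h_s(F)+\chi(F/R)\big(a|z|^2-\beta F\big).
\]
Then $K_s\in\FF(X)$ and $K_0\ge H$, and $s\mapsto K_s$ is continuous for the uniform distance.

We have $K_{s_1}\le LF+CF^2/s_1$, with $C$ independent of $s_1$ and $R$. Since $E\subset L^4$, on the dilate $\Lambda T$ we get
\[
\Ac_{K_{s_1}}\ge\Lambda^2\inf_TQ_L-C'\Lambda^4/s_1.
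\]
Choosing first $\Lambda$ and then $s_1$ large, we make this exceed $L+1$. Thus $\rho_1(K_{s_1})>L$.

We claim that for large $R$, the number $L$ is not a critical value of any $\Ac_{K_s}$. Every orbit lies in $\{F\le R\}$ or in $\{F\ge R\}$. Constant orbits have action $0$. A nonconstant orbit in $\{F\le R\}$ lies on a level $F=t$ with $\tau=h_s'(t)\in\Spec$, and its action is $t\tau-h_s(t)$. If $\tau>L$, convexity shows that the action is at least $\tau$. If $\tau<L$, then $t<1+2\delta$ and the action is less than $L$.

On $\{F\ge R\}$, the function $K_s$ equals $R\,K(z/\sqrt R)$ minus a positive constant, where $K=\beta F+\chi(F)(a|z|^2-\beta F)$. The action of a $1$-periodic orbit of $K$ is the integral along it of
\[
\tfrac12z\cdot\nabla K-K=\chi'(F)\,F\,\big(a|z|^2-\beta F\big).
\]
The $1$-periodic orbits of $K$ in $\{F\ge1\}$ form a compact set. Each of them meets $\{1<F<2\}$, because $\beta\notin\Spec$ and $a\notin\pi\Z$. So their actions have a positive lower bound $\alpha_0$. The corresponding orbits of $K_s$ have action at least $R\alpha_0$, which exceeds $L$ for large $R$. This proves the claim.

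By Lemma \ref{lem:basic}, $\rho_1(K_s)$ is continuous in $s$ and never equals $L$. Hence $\rho_1(H)\ge\rho_1(K_0)>L$.
\end{proof}

\subsection{Dimension six}

\begin{proof}[Proof of Theorem \ref{thm:B}(a)]
Take $p=2$, write $z=(z',z'')$, and put
\[
\psi(z,y)=\frac{|y^2-z'\overline{z''}|^2}{|z|^2+|y|^2},\qquad F=\pi|z|^2+\eps\psi.
\]
The function $F$ is positive away from the origin, since $\psi(0,y)=|y|^2$. The zero set of $\psi$ is the cone $\mathcal C=\{y^2=z'\overline{z''}\}$. The map $(a,b)\mapsto(a^2,\bar b^2,ab)$ identifies $\C^2/\{\pm1\}$ with $\mathcal C$. So the link $\mathcal C\cap S^5$ is a smooth copy of $\R P^3$. On $\mathcal C$ we have $|y|^2\le|z|^2/2$.

The map $z/|z|$ from the link to $S^3$ is generically two-to-one, so it is zero on $H^3(\,\cdot\,;\Ftwo)$. Fix $\mu\in(0,1)$ so small that
\[
O=\{\kappa\in\C^3\mid\psi(\kappa)<\mu|\kappa|^2\}
\]
lies in the cone over a tubular neighborhood of the link on which $z\ne0$. Then $O$ satisfies the cohomological hypothesis of Lemma \ref{lem:critup}.

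The kernel of the quadratic form $Q(x)=A(x)-\pi\int|z|^2dt$ consists of the loops $(e^{2\pi it}z_1,y_0)$. Write $\kappa=(z_1,y_0)$, and decompose a loop as its kernel component plus $x_++x_-$. Here $x_-$ collects the modes $j\le0$ of $z$ and $j<0$ of $y$. Then
\[
Q(x)=Q(x_+)+Q(x_-),\qquad Q(x_+)\ge\tfrac14\|x_+\|^2,\qquad Q(x_-)\le-\tfrac12\|x_-\|^2.
\]
The function $\psi$ is constant along each loop in the kernel, and $\nabla\psi$ is Lipschitz. Hence
\[
\int_0^1\psi(x)\,dt=\psi(\kappa)+O\big(|\kappa|\,\|x_++x_-\|+\|x_++x_-\|^2\big).
\]
For $L=1-\lambda\eps$, with $0\le\lambda\le1$ and $\eps$ small, it follows that
\begin{equation}\label{eq:expand}
\Big|Q_L(x)-Q(x)-\eps\big(\lambda\pi|z_1|^2-\psi(\kappa)\big)\Big|\le C\eps^2|\kappa|^2+\tfrac18\|x_++x_-\|^2.
\end{equation}

First take $\lambda=\mu/2\pi$. If $x_+=0$ and $Q_L(x)>0$, then \eqref{eq:expand} gives $\psi(\kappa)<(\mu/2+C\eps)|\kappa|^2$. So $\kappa\in O$ for small $\eps$. By Lemma \ref{lem:critup},
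\[
c_1^{EH}(X)\le1-\frac{\mu\eps}{2\pi}.
\]

Now take $\lambda=\mu/4\pi$, and let
\[
T=\{x\mid x_-=0,\ \kappa\in\mathcal C,\ |\kappa|^2+\|x_+\|^2=1\}.
\]
This set is bounded and invariant. On it, \eqref{eq:expand} gives
\[
Q_L\ge\tfrac18\|x_+\|^2+\eps(\mu/6-C\eps)|\kappa|^2,
\]
which has a positive lower bound for small $\eps$. The set $T\cap V_N$ is the join $\R P^3*S^{2d-5}$, a rational homology sphere of dimension $2d-1$. By the Gysin sequence its index is at least $d$. By Lemma \ref{lem:critlow},
\[
c_1^{GH}(X)\ge1-\frac{\mu\eps}{4\pi}>c_1^{EH}(X).\qedhere
\]
\end{proof}

\subsection{Large ratios}

The domain in Theorem \ref{thm:B}(b) is modeled on a family of cylinders. The disc factors of the cylinders lie in a line bundle whose Chern class is even but has a nonzero top power.

\begin{proof}[Proof of Theorem \ref{thm:B}(b)]
Let $m=\lfloor n/2\rfloor-1\ge1$ and $p=m+1$, and let $0<L<m+1$.

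\emph{Step 1: the domain.} The manifold $B=(S^2)^m$ embeds in $\R^{2m+1}$. Since $n-p\ge m+1$, it embeds in the unit sphere of $\C^{n-p}$. Let $\mathcal N$ be an open tubular neighborhood of $B$ in that sphere.

As $\dim B=2m$, every complex line bundle on $B$ is pulled back from $\C P^m$. So there is a smooth line subbundle $\ell\subset\mathcal N\times\C^p$ whose Chern class is twice the sum of the $m$ standard generators of $H^2(B;\Z)$. Thus
\begin{equation}\label{eq:chern}
c_1(\ell)\equiv0\pmod2,\qquad\langle c_1(\ell)^m,[B]\rangle=2^mm!\ne0.
\end{equation}
For $b\in\mathcal N$, let $p_b$ be the orthogonal projection of $\C^p$ onto $\ell_b$. Write $\hat y=y/|y|$. Choose a smooth function $\chi:\C^n\setminus\{0\}\to[0,1]$, homogeneous of degree zero, which is supported in $\{y\ne0,\ \hat y\in\mathcal N\}$ and equals $1$ on $\{\hat y\in B,\ |z|\le|y|\}$. For $0<\eps\le1\le R$, define
\begin{align*}
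F_0(z,y)&=\pi|z|^2-\pi\chi(z,y)\,|z-p_{\hat y}z|^2,\\
F_1(z,y)&=F_0(z,y)+\eps(|z|^2+|y|^2),\\
F(z,y)&=F_1(z,y/R).
\end{align*}
Then $F_0\ge0$, and $X=\{F\le1\}$ is a smooth star-shaped domain. With $C$ independent of $\eps$,
\begin{equation}\label{eq:lip}
|F_1(v+v')-F_1(v)|\le C(|v|+|v'|)|v'|\qquad(v,v'\in\C^n).
\end{equation}

\emph{Step 2: the lower bound.} For $b\in B$, let $E_b$ be the space of loops $z$ in $\C^p$ that have only positive modes and satisfy $p_bz_j=0$ for $1\le j\le m$. On $E_b$,
\[
A(z)-L\pi\int_0^1|p_bz|^2dt\ge\gamma\|z\|^2,\qquad\gamma=\tfrac12\Big(1-\frac L{m+1}\Big)>0.
\]
For $\Lambda\ge1$, let $T$ be the set of loops $(z,\Lambda Rb+y')$ such that $b\in B$, $z\in E_b$, the loop $y'$ has only positive modes, and $\|z\|^2+\|y'\|^2=1$. It is bounded and invariant. Pointwise we have
\[
F_0(z,\Lambda b)\le\pi|p_bz|^2+\pi|z|^4/\Lambda^2.
\]
Together with \eqref{eq:lip} and the embedding $E\subset L^4$, this gives
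\[
Q_L\ge\gamma-C'\big(\Lambda^{-2}+\eps\Lambda^2+\Lambda/R\big)\qquad\text{on }T.
\]
Fix $\Lambda$ large and then $\eps$ small. For all large $R$ we then have $Q_L\ge\gamma/2$ on $T$.

For $N\ge m$, the set $T\cap V_N$ is the sphere bundle of a subbundle $\mathcal E\subset B\times V^+$ whose orthogonal complement is $\ell^{\oplus m}$. It is a closed oriented manifold of dimension $2d-1$. The Thom class of $V^+$ restricts on $\mathcal E$ to $c_1(\ell)^m$ times the Thom class of $\mathcal E$. By \eqref{eq:chern}, the equivariant map
\[
T\cap V_N\to S,\qquad x\mapsto x^+,
\]
therefore has degree $\pm2^mm!$. An equivariant map of nonzero degree between closed oriented manifolds is injective on rational equivariant cohomology. So $\FR(T\cap V_N)\ge d$, and Lemma \ref{lem:critlow} gives $c_1^{GH}(X)\ge L$.

\emph{Step 3: the upper bound.} Write a loop as $x=(z,y_0+y')$, where $y'$ has mean zero. Apply \eqref{eq:lip}, and use the term $\eps(|z|^2+|y_0/R|^2)$ to absorb the cross term. This gives, pointwise,
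\[
F(z,y_0+y')\ge F_0(z,y_0/R)-C_\eps R^{-2}|y'|^2.
\]
Increase $R$ so that $C_\eps R^{-2}\le\pi$. Suppose that $x_+=0$. Then $A(y')\le-\pi\int|y'|^2dt$ and $A(z)\le\pi|z_1|^2$, so
\[
Q_1(x)\le\pi|z_1|^2-\int_0^1F_0(z,y_0/R)\,dt.
\]
If $y_0\ne0$ and $\hat y_0\in\mathcal N$, the integral is at least $\pi|p_{\hat y_0}z_1|^2$. Otherwise it is at least $\pi|z_1|^2$. So $Q_1(x)>0$ implies that $(z_1,y_0)$ lies in
\[
O=\{(z,y)\in\C^n\mid y\ne0,\ \hat y\in\mathcal N,\ z\notin\ell_{\hat y}\}.
\]

The inclusion into $O$ of the sphere bundle $S(\ell^\perp)$ over $B$ is a homotopy equivalence. Let $\sigma\in H^{2m+1}(S(\ell^\perp);\Ftwo)$ be the pullback of the generator from $\C^p\setminus\{0\}$. Its coboundary, in the pair formed by the disc and sphere bundles of $\ell^\perp$, is the restriction of the Thom class of $\C^p$. That is $c_1(\ell)$ times the Thom class of $\ell^\perp$, which is zero modulo $2$ by \eqref{eq:chern}. Hence $\sigma$ comes from $H^{2m+1}(B;\Ftwo)=0$. Lemma \ref{lem:critup} gives $c_1^{EH}(X)\le1$.
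\end{proof}

\end{document}
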